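\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{hyp}[thm]{Hypothesis}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fr}{\mathfrak r}
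\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fs}{\mathfrak s}
\newcommand{\bB}{\mathbf B}
\newcommand{\bP}{\mathbf P}
\newcommand{\bD}{\mathbf D}
\newcommand{\tD}{\widetilde\Delta}
\newcommand{\tN}{\widetilde\nabla}
\newcommand{\tO}{\widetilde{\mathcal O}}
\newcommand{\ho}{\widehat\otimes}

\title{Multiplicities of companion points and companion constituents\\ in the generalized Steinberg case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\rho$ be a Galois representation occurring in the completed cohomology of a definite unitary group, under the Taylor--Wiles assumptions. Suppose that at a place above $p$ it is de Rham with regular weights and corresponds to an arbitrary discrete series of $\GL_n$, or more generally to a generic representation with multiplicity free cuspidal support. Thus $\rho$ need not be trianguline. We prove a classicality theorem, and we determine all companion points of $\rho$ and all Orlik--Strauch representations in its locally analytic socle, with their exact multiplicities. The multiplicities are numbers of generators of explicit sheaves on the Steinberg variety. The proof combines a self-duality of the patching functor with the absence of torsion in the local class groups of Schubert varieties of type $A$.
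\end{abstract}

\tableofcontents

\section{Introduction}

Fix an odd prime $p$ and an integer $n\ge2$. Breuil's socle conjecture \cite{Br} predicts which locally analytic representations of Orlik--Strauch type embed in a Hecke eigenspace of $p$-adic automorphic forms. He \cite{He} proved a version of it at Steinberg points, over $p$-adic fields other than $\mathbb Q_p$ and under a hypothesis on the trianguline variety. We treat every generalized Steinberg representation $\mathrm{St}_k(\pi_0)$, with $\pi_0$ cuspidal on $\GL_{n/k}$, without these restrictions, and we compute how many times each constituent occurs.

We first fix the global data. Let $F/F^+$ be a CM extension in which all places above $p$ split, and let $\mathbb G$ be the unitary group of a totally definite hermitian form of rank $n$. Fix a place $\wp\mid p$ of $F^+$, put $L=F^+_\wp$, and identify $\mathbb G(L)$ with $G=\GL_n(L)$. The coefficient field $E/\mathbb Q_p$ is finite and is enlarged when needed. Fix a level $U^\wp=\prod_{v\ne\wp}U_v$ and an irreducible algebraic representation $\mathcal V$ of $\prod_{v\mid p,\,v\neq\wp}\mathbb G(F_v^+)$. Let $\widehat S(U^\wp,\mathcal V)$ be the Banach representation of $G$ on continuous automorphic forms of this level and weight. For $\rho:\Gal_F\to\GL_n(E)$ with Hecke ideal $\fm_\rho$, put
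\[\Pi(\rho)=\widehat S(U^\wp,\mathcal V)[\fm_\rho]^{\an},\qquad \rho_L=\rho|_{\Gal_L}.\]
One may also impose types at the other places above $p$, as in \cite{He}; see \S\ref{s:patch}.

\begin{hyp}\label{TW}
The extension $F/F^+$ is unramified at the finite places and $\mu_p\not\subset F$. The group $\mathbb G$ is quasi-split at the finite places, and $U_v$ is hyperspecial for $v$ inert. The reduction $\overline\rho$ is absolutely irreducible, and $\overline\rho(\Gal_{F(\mu_p)})$ is adequate.
\end{hyp}

\begin{hyp}\label{loc}
The representation $\rho_L$ is de Rham, with Hodge--Tate weights $h_{\tau,1}>\dots>h_{\tau,n}$ at each $\tau:L\to E$. Its Weil--Deligne representation is $(r_1\oplus\dots\oplus r_k,N)$, with the $r_i$ absolutely irreducible and pairwise non-isomorphic. The component $N_{ij}:r_j\to r_i$ is non-zero whenever $r_i\cong r_j\otimes|\cdot|$.
\end{hyp}

The conditions on $(r_i)$ and $N$ hold for every $\mathrm{St}_k(\pi_0)$. The last one is automatic if $\rho$ is classical.

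A \emph{refinement} $\cF$ is an ordering of the $r_i$ for which each $r_1\oplus\dots\oplus r_i$ is stable under $N$. There is only one for $\mathrm{St}_k(\pi_0)$. It defines a standard parabolic subgroup $P=L_PN_P$ with blocks of sizes $\dim r_i$, and a cuspidal representation
\[\sigma=\boxtimes_i\,\mathrm{rec}^{-1}(r_i)\,|\det|^{(n-1)/2}\]
of $L_P$. Write $\mathbf G=\prod_\tau\GL_{n,E}\supset\bP\supset\bB$, with Lie algebras $\fg\supset\fp\supset\fb$, Weyl group $W$ and flag variety $\Fl=\mathbf G/\bB$. Let $W^P$ be the set of longest representatives of $W_P\backslash W$. In a basis of $D_{\rm dR}(\rho_L)$ adapted to $\cF$, the Hodge flag lies in $\bP w_\cF\bB/\bB$ for a unique $w_\cF\in W^P$.

Put $\lambda=(h_{\tau,i}+i-1)_{\tau,i}$ and $\lambda_w=ww_0\cdot\lambda$. For $w\in W^P$, the Orlik--Strauch representation $\cF_{\overline P}^G(L(\lambda_w)^*,\sigma\delta_P^{-1/2})$ has a unique irreducible quotient $C(w)$. The representation $C(w_0)$ is locally algebraic and does not depend on $\cF$. Let $J_P$ be Emerton's Jacquet functor, and let $V_P(\mu)$ be the algebraic representation of $L_P$ of highest weight $\mu$. We say that $\rho$ \emph{lies on a Bernstein eigenvariety} if
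\begin{equation}\label{point}
\Hom_{L_{P'}}\big(\sigma'\delta_{P'}^{1/2}\otimes V_{P'}(\mu),\,J_{P'}(\Pi(\rho))\big)\ne0
\end{equation}
for some standard parabolic $P'$, cuspidal $\sigma'$ and $P'$-dominant integral weight $\mu$.

\begin{thm}[Classicality]\label{A}
Assume Hypotheses \ref{TW} and \ref{loc}, and that $\rho$ lies on a Bernstein eigenvariety. Then $m:=\dim\Hom_G(C(w_0),\Pi(\rho))$ is positive.
\end{thm}

To state the multiplicities, write $\fb_F\supset\fn_F$ for the stabilizer of a flag $F$ and its nilradical. Let
\[X=\{(\nu,F)\in\fb\times\Fl:\ \nu\in\fb_F\},\qquad x_u=(0,u\bB)\quad(u\in W).\]
Let $X_w$ be the closure of the preimage of $\bB w\bB/\bB$, and let $\overline X_w\subset X_w$ be the subscheme where the diagonal of $\nu$ vanishes. Let $X^P\subset X$ be the subscheme where $\nu$ lies in the solvable radical of $\fp$. For $w\in W^P$, let $X_w^P\subset X^P$ be the closure of the preimage of $\bP w\bB/\bB$. We define two numbers.
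\begin{itemize}
\item $a(w,u)$ is the minimal number of generators at $x_u$ of the ideal $\mathcal J_w\subset\cO_{\overline X_w}$ generated by the functions on $X$ that vanish on $\bigcup_{v<w}X_v$.
\item $b_P(w,u)$ is the minimal number of generators at $x_u$ of the sheaf $\omega_{X_w}|_{X_w^P}$ modulo torsion.
\end{itemize}
Both are positive if $w\ge u$ and zero otherwise.

\begin{thm}[Companion points]\label{B}
Keep the assumptions of Theorem \ref{A}. For every refinement $\cF$ and every $w\in W^P$,
\[\dim\Hom_{L_P}\big(\sigma\delta_P^{1/2}\otimes V_P(\lambda_w),J_P(\Pi(\rho))\big)=m\,b_P(w,w_\cF).\]
Every triple $(P',\sigma',\mu)$ satisfying \eqref{point} is of the form $(P,\sigma,\lambda_w)$ for some $\cF$ and $w\ge w_\cF$.
\end{thm}

\begin{thm}[Socle]\label{C}
Keep the assumptions of Theorem \ref{A}. For every refinement $\cF$ and every $w\in W^P$,
\[\dim\Hom_G(C(w),\Pi(\rho))=m\,a(w,w_\cF).\]
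No other irreducible Orlik--Strauch representation embeds in $\Pi(\rho)$.
\end{thm}

The number $a(w,u)$ depends neither on $P$ nor on the inertial type. It equals $1$ if the Schubert variety $Y_w=\overline{\bB w\bB/\bB}$ is smooth at $u$, and it is at least the Cohen--Macaulay type of $Y_w$ at $u$ (Proposition \ref{explicit}). For example, let $n=2r$ with two blocks of size $r$. Suppose that at some $\tau$ the $b$-dimensional step of the Hodge flag lies in the first block. Then one constituent occurs at least $\binom{r-1}{b-1}m$ times in the socle (Remark \ref{example}).

The existence of companion constituents is due to Breuil--Hellmann--Schraen \cite{BHS} at generic crystalline points. It was extended by Wu \cite{Wu} to non-regular weights, and by Breuil--Ding \cite{BD} to generic potentially crystalline points. For $k=n$ our theorems contain \cite[Theorems 1.2--1.4]{He}. The hypothesis on the trianguline variety made there is a case of the local companion points conjecture, for which see Qian \cite{Qian}; we do not use it. For $k<n$, \cite{He} studies the local deformation spaces only. As for multiplicities, the lower bound $m$ at generic crystalline points is \cite[Proposition A.1]{BD2}. Exact values at such points were found for $n=3$ by Hellmann--Hernandez--Schraen \cite{HHS}. We take from them the deformed patching functor and the idea of comparing it with Bezrukavnikov's functor.

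Here is the method. The deformation space attached to $\cF$ is formally smooth over $X^P$, even when $N\ne0$. Patching attaches Cohen--Macaulay modules on $X_w^P$ to the deformed parabolic Verma module and to its dual. The Weyl character formula shows that their ranks do not depend on $w$, which gives classicality and existence. Hecke operators away from $\wp$ then reduce us to rank one, where the two modules are divisor classes. Their difference is computed in category $\cO$, and a global duality shows that their sum is the canonical class. This determines them, because the class group is torsion free. The use of self-duality and class groups to identify a patched module is due to Manning \cite{Man}, for Shimura curves and places away from $p$.

We do not treat repeated constituents $r_i$, nor subrepresentations that are not of Orlik--Strauch type. We compare the two functors on standard, costandard and simple objects, and do not claim an isomorphism of functors.

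\section{Preliminaries}

\subsection{General notation}

Normalizations are those of \cite{BHS}; the cyclotomic character has Hodge--Tate weight $1$. Put $K=\GL_n(\cO_L)$ and $\theta(g)={}^tg^{-1}$. A superscript $\theta$ denotes twisting a representation by $\theta$. Let $\fz$ be the centre of the Levi subalgebra of $\fp$, with coordinates $z_{\tau,i}$, and put
\[\fr=\fz\oplus\fn_P,\qquad \Lambda=E[[z_{\tau,i}]].\]
For a Cohen--Macaulay module $\mathcal N$ of dimension $d$ over a complete local ring, $\mathcal N^\dagger$ is the Matlis dual of $H^d_\fm(\mathcal N)$. It equals $\Hom_A(\mathcal N,\omega_A)$ for any $d$-dimensional complete local ring $A$ over which $\mathcal N$ is finite.

\subsection{The deformed category $\cO$}\label{s:O}

Let $\chi:\fp\to\Lambda$ send $x$ to $\sum z_{\tau,i}\operatorname{tr}(x_{\tau,i})$, where the $x_{\tau,i}$ are the diagonal blocks. Put $L_w=L(\lambda_w)$. Let $\tO^P$ be the category of finitely generated $U(\fg)\otimes\Lambda$-modules $M$ with two properties: the action $x\mapsto x-\chi(x)$ of $\fp$ integrates to an algebraic action of $\bP$, and the constituents of $M/\fm_\Lambda$ are among the $L_w$, $w\in W^P$. We use its standard properties; see \cite{Soe} and \cite[\S2]{HHS}. It is abelian, and has a projective generator filtered by the modules
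\[\tD_w=U(\fg)\otimes_{U(\fp)}(V_P(\lambda_w)\otimes\Lambda_\chi).\]
It becomes semisimple over the fraction field of $\Lambda$.

Let $\tN_w$ be the sum of the $\Lambda$-duals of the weight spaces of $\tD_w$, with $\fg$ acting through transposition. For $M$ of finite length define $M^\vee$ in the same way with $E$-duals. Write $\Delta_w,\nabla_w$ for the reductions modulo $\fm_\Lambda$. The canonical map $\tD_w\to\tN_w$ is injective with $\Lambda$-torsion cokernel, and the image of $\Delta_w\to\nabla_w$ is $L_w$. Weyl's formula gives
\begin{equation}\label{weyl}
[L_{w_0}]=\sum_{w\in W^P}\mathrm{sgn}(ww_0)[\Delta_w].
\end{equation}
After localizing at a prime $\fs$ of $\Lambda$, the objects killed by a power of $\fs$ have finite length. The classes $[\tD_v/\fs]$ form a basis of their Grothendieck group, by highest weight theory over the residue field of $\fs$. We add a superscript $B$ to refer to the case $P=B$; thus $\tO^P\subset\tO^B$.

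\subsection{Orlik--Strauch representations}\label{s:OS}

Let $\Pi$ be an admissible Banach representation of $G$, and let $M\in\tO^P$ have finite length. Let $P$ act on $M$ by the algebraic action multiplied by $\exp\big(\sum z_{\tau,i}\,\tau(\log\det g_i)\big)$, where $\log p=0$. Then $\mathsf V(M)=\Hom_\fg(M,\Pi^{\an})$ is a smooth representation of $P$.

Let $\zeta\in L_P$ be the scalar $p^{k-i}$ on the $i$-th block, and let $c$ be its eigenvalue on $\sigma\delta_P^{1/2}$. For a congruence subgroup $N_0$ of $N_P$, let $U$ be the normalized Hecke operator of $\zeta$ on $\mathsf V(M)^{N_0}$. Its generalized eigenspace for $c$ is a smooth representation $J_\Pi(M)$ of $L_P$, independent of $N_0$ \cite[\S\S3.3--3.4]{Em}.

If $\fm_\Lambda M=0$, put $\mathbf I(M)=\cF^G_{\overline P}(M^*,\sigma\delta_P^{-1/2})$, where $M^*$ is the graded contragredient. The adjunction formulas \cite[Th\'eor\`eme 4.3]{Br} and \cite[Theorem 3.5.6]{Em} give
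\begin{equation}\label{adj}
\Hom_G(\mathbf I(M),\Pi^{\an})=\Hom_{L_P}(\sigma\delta_P^{1/2},J_\Pi(M)).
\end{equation}
For $M=\Delta_w$ the right side is $\Hom_{L_P}(\sigma\delta_P^{1/2}\otimes V_P(\lambda_w),J_P(\Pi^{\an}))$. These statements hold for any cuspidal pair and any integral block.

Let $Q\supset P$ be the parabolic subgroup of $G$ that is maximal for $L_w$. By \cite{OS}, the constituents of $\mathbf I(L_w)$ correspond to those of the smooth induction of $\sigma\delta_P^{-1/2}$ from $\overline P\cap L_Q$ to $L_Q$. Call $i,j$ \emph{linked} if $r_i\cong r_j|\cdot|^{\pm1}$. As the $r_i$ are distinct, this induction is multiplicity free, and its constituents correspond to the orientations of the linked pairs inside the blocks of $Q$ \cite[\S2]{Zel}. Each constituent is the unique irreducible quotient of the induction from any ordering compatible with its orientation. Hence:
\begin{equation}\label{other}
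\parbox{0.85\textwidth}{every constituent of $\ker(\mathbf I(L_w)\to C(w))$ is a quotient of the analogue of $\mathbf I(L_w)$ for an ordering of the $r_i$ that is not a refinement.}
\end{equation}

\section{Local models}

\subsection{The varieties $X^P_w$}

We have $X^P=\{(\nu,F)\in\fr\times\Fl:\nu\in\fb_F\}$. Let $\kappa_1:X^P\to\fz$ be the projection, and let $\kappa_2$ record the eigenvalues of $\nu$ on the graded pieces of $F$. The preimage $V_w$ of $O_w=\bP w\bB/\bB$ is a vector bundle over $O_w$, with fibre $\fz\oplus(\fn_P\cap\fn_F)$ at $F=w\bB$. Its dimension is $\dim\fz+\dim\Fl$. So the $X_w^P$, $w\in W^P$, are the irreducible components of $X^P$, and the fibres of $\kappa_1$ have pure dimension $\dim\Fl$. On $X_w^P$ we have $\kappa_2=w^{-1}\kappa_1$.

Let $\Omega_u=u\overline{\bB}\bB/\bB$. A cocharacter of the diagonal torus, combined with a scaling of $\nu$, contracts $\fr\times\Omega_u$ to $x_u$. The point $x_u$ lies on $X_w^P$ exactly when $u\le w$. In that case $X_w^P\cap(\fr\times\Omega_u)$ is the spectrum of a positively graded domain, so the completed local ring of $X^P_w$ at $x_u$ is a domain.

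\begin{lem}\label{R1}
The variety $X_w^P$ is regular in codimension one.
\end{lem}

\begin{proof}
Let $(\nu,F)\in X_w^P$ and $\mathfrak h=\fp\cap\fb_F$. Always $[\mathfrak h,\nu]\subset\fn_P\cap\fn_F$. We show that $X_w^P$ is smooth at $(\nu,F)$ if equality holds.

A tangent vector to the fibre of $(\kappa_1,\kappa_2)$ is a pair $(\dot\nu,\xi)\in\fn_P\times\fg/\fb_F$ with $\dot\nu-[\xi,\nu]\in\fn_F$. Then $[\xi,\nu]\in\fn_P+\fn_F=\mathfrak h^\perp$ for the trace form, so $\xi\in[\mathfrak h,\nu]^\perp=\fp+\fb_F$. Given $\xi$, the vector $\dot\nu$ is determined modulo $\fn_P\cap\fn_F$. So these pairs form a space of dimension at most $\dim\Fl$. As $\kappa_2=w^{-1}\kappa_1$ on $X_w^P$, its tangent space has dimension at most $\dim\fz+\dim\Fl$, as required.

The complement of $V_w$ in $X_w^P$ lies in the union of the sets $V_v\cap\{z_{\tau,i}=z_{\tau,j}\}$ with $i<j$, because elsewhere $(\kappa_1,\kappa_2)$ determines the component. These sets are irreducible of dimension $\dim X_w^P-1$, and our equality is an open condition on each. It remains to find one point of each set where it holds.

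Take $F=v\bB$, and take $z\in\fz$ general on the hyperplane. Let $\mathfrak e$ be the intersection of $\fn_F$ with the $(i,j)$-block at $\tau$. The stabilizer of $F$ in the Levi subgroup of $\bP$ is a Borel subgroup of that Levi. It has finitely many orbits on the block, represented by partial permutation matrices. Choose $e$ in its open orbit on $\mathfrak e$, and put $\nu=z+e$. Then $[\mathfrak h,\nu]\supset\mathfrak e$. Moreover $\operatorname{ad}\nu$ is invertible on the sum of the non-zero eigenspaces of $\operatorname{ad}z$ in $\fn_P\cap\fn_F$, and this sum is a complement to $\mathfrak e$.
\end{proof}

\subsection{Class groups}

In this subsection the base field is $\overline E$. A \emph{cone} is the spectrum of a finitely generated normal graded domain $A=\bigoplus_{d\ge0}A_d$ with $A_0=\overline E$. Its units are constant, each divisor class is represented by a homogeneous divisor, and $\Cl(A)=\Cl(A_\fm)\subset\Cl(\widehat A)$, where $\fm$ is the vertex \cite[\S10]{Fos}.

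\begin{lem}\label{complete}
Every torsion element of $\Cl(\widehat A)$ lies in $\Cl(A)$.
\end{lem}

\begin{proof}
Let $I$ be a divisorial ideal of $\widehat A$ with $I^{(\ell)}=(f)$, and let $\partial$ be the Euler derivation. The operator $\partial'=\partial-\partial f/(\ell f)$ preserves $I$, as one checks at the primes of height one. On $\widehat A_{\ge d}I/\widehat A_{>d}I$, its eigenvalues are of the form $d+e$ with $e$ an eigenvalue on $I/\fm I$. So $I$ is the product of finite-dimensional generalized eigenspaces $I_e$, and $A_dI_e\subset I_{d+e}$. The graded $A$-module $\bigoplus I_e$ is generated by homogeneous lifts of a basis of $I/\fm I$, and its completion is $I$. By faithful flatness it is reflexive of rank one at $\fm$.
\end{proof}

\begin{lem}\label{schubert}
For $u\le w$ in $W$, the group $\Cl(Y_w\cap\Omega_u)$ is torsion free.
\end{lem}

\begin{proof}
The variety $Y_w\cap\Omega_u$ is the product of an affine space and the cone $Z=Y_w\cap\overline{\bB}u\bB/\bB$, of dimension $d=\ell(w)-\ell(u)$. We argue by induction on $d$. In type $A$, the slice along a component of the singular locus has dimension at least $3$, and is either a non-degenerate quadric cone or a variety of matrices of rank at most one \cite{Cor}. So for $d\le3$ the cone $Z$ is an affine space or $\{xy=zt\}$, and $\Cl(Z)$ is $0$ or $\mathbb Z$.

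Let $d\ge4$, and suppose that a homogeneous divisor $D$ has prime order $\ell$ in $\Cl(Z)$. Write $\ell D=\operatorname{div}f$. The normalization $Z'$ of $Z$ in the field generated by $f^{1/\ell}$ is again a cone. Any point of $Z^*=Z\setminus\{u\}$ is a $\bB$-translate of some $v>u$. By induction $D$ is Cartier on $Z^*$, so $Z'\to Z$ is a $\mu_\ell$-torsor over $Z^*$.

For $u<v<w$ put $Z_v^*=Z^*\cap Y_v$, an irreducible variety. The torsor is trivial over $Z_v^*$. If $\dim Z_v^*\ge2$, this is because $Z_v^*$ has only constant units and, by induction, no torsion in its Picard group. If $\dim Z_v^*=1$, it lies in some $Z_{v'}^*$ of dimension $2$.

The sets of sections over the $Z_v^*$ thus form a local system on the open Bruhat interval $(u,w)$. The order complex of this interval is a sphere of dimension $d-2\ge2$ \cite{BW}, so the local system is trivial. An intersection of two of the $Z_v^*$ is a union of smaller ones. Hence the preimage in $Z'$ of $\bigcup_vZ_v^*$ is a disjoint union of $\ell$ non-empty closed subsets.

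On the other hand, $\bigcup_vZ_v^*$ is the zero set in $Z^*$ of a homogeneous function, namely the extremal Pl\"ucker coordinate of $w$ for a very ample line bundle. Its zero set in $\operatorname{Proj}\cO(Z')$ is connected, being an ample divisor on a normal projective variety of dimension at least $2$. So the preimage is connected, a contradiction.
\end{proof}

\begin{pro}\label{class}
Let $w\in W^P$, $u\le w$ and $s\ge0$. The normalization of $\widehat\cO_{X_w^P,x_u}[[t_1,\dots,t_s]]$ has torsion free class group. This holds over $E$ as well.
\end{pro}

\begin{proof}
Let $\Spec A$ be the normalization of $X_w^P\cap(\fr\times\Omega_u)$. The ring in question is the completion of the cone $A[t_1,\dots,t_s]$. By Lemma \ref{complete} it suffices to treat $\Cl(A)$.

The bundle $V_w$ defines a map from $O_w$ to a Grassmannian of subspaces of $\fr$. Since $Y_w=\overline{O_w}$ is normal, this map extends to a smooth open subset $Y'$ whose complement has codimension at least $2$. The resulting vector bundle is closed in $\fr\times Y'$, so it is the part of $X_w^P$ over $Y'$. Its restriction $V'$ to $Y'\cap\Omega_u$ is open in $\Spec A$. It has only constant units, and $\Cl(V')=\Cl(Y_w\cap\Omega_u)$. Therefore $\Cl(A)$ is an extension of $\Cl(Y_w\cap\Omega_u)$ by the free group on the prime divisors outside $V'$. Now apply Lemma \ref{schubert}. The class group over $E$ injects into the one over $\overline E$ by faithful flatness.
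\end{proof}

\subsection{The case of Galois representations}

Assume Hypothesis \ref{loc}, fix a refinement $\cF$, and put $u=w_\cF$. Let $\mathcal R$ be the Robba ring and $\bD=D_{\rm rig}(\rho_L)[1/t]$. By Berger's equivalence, the subobjects of $\bD$ correspond to those of its Weil--Deligne representation. So $\cF$ defines a filtration of $\bD$, with graded pieces $\bD_i$ corresponding to the $r_i$.

Let $R_{\rho_L}$ be the lifting ring of $\rho_L$ on Artinian local $E$-algebras $A$. Consider the lifts $\rho_A$ endowed with a lift of the filtration whose graded pieces are $\bD_i(\eta_i)$, for characters $\eta_i:L^\times\to1+\fm_A$. The $\eta_i$ are unique, and this functor is represented by a quotient $R_\cF$ of $R_{\rho_L}$. The proof in \cite[\S6.2]{BD} uses only that $\End(\bD_i)=E$ and $\Hom(\bD_i,\bD_j)=0$ for $i\neq j$; compare \cite[\S3.3]{He}.

Choose a basis of $D_{\rm dR}(\rho_L)$, adapted to $\cF$, in which the Hodge flag is $u\bB$. Let $R_\cF^\square$ classify in addition an adapted basis of $D_{\rm pdR}(\rho_A)$ lifting it. This is a power series ring over $R_\cF$. Fontaine's operator $\nu$ and the Hodge flag define a map $\widehat\cO_{X^P,x_u}\to R_\cF^\square$ \cite[\S\S6.1--6.3]{BD}. Under it $\kappa_1$ gives the weights of the $\eta_i$, and $\kappa_2$ gives the variation of the Sen weights of $\rho_A$. The lift is de Rham exactly when $\nu=0$.

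\begin{pro}\label{smooth}
The map $\widehat\cO_{X^P,x_u}\to R_\cF^\square$ is formally smooth, and $\dim R_\cF=n^2+\dim X^P$.
\end{pro}

\begin{proof}
Let $\mathcal X$ be the formal scheme of deformations of $\bD$, with a filtration as above and an adapted basis of $D_{\rm pdR}$. By \cite[Lemma 3.2.2 and Proposition 3.5.1]{BHS}, a deformation of $D_{\rm rig}(\rho_L)$ is the same as a deformation of $\bD$ together with a $\nu$-stable lift of the Hodge flag. So $R_\cF^\square$ is formally smooth of relative dimension $n^2$ over $\mathcal X\times_{\widehat\fr}\widehat X^P_{x_u}$. It suffices to show that $\nu:\mathcal X\to\widehat\fr$ is formally smooth of relative dimension $\dim\fp$.

Let $\mathbf A\subset\bD\otimes\bD^\vee$ consist of the endomorphisms that preserve the filtration and are scalar on each graded piece. For any de Rham $(\varphi,\Gamma)$-module $D$ and large $j$ we have $H^*(D[1/t])=H^*(t^{-j}D)$ and, by Tate duality, $H^2(t^{-j}D)=0$. Hence characters and extension classes can be lifted step by step, and $\mathcal X$ is formally smooth. Its dimension is
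\[h^1(\mathbf A)-h^0(\mathbf A)+\dim\fp=\dim\fr+\dim\fp.\]
Its tangent map to $\fr$ has the same image as
\begin{equation}\label{tangent}
H^1(\mathbf A)\longrightarrow H^1(\Gal_L,W_{\rm dR}(\mathbf A))=\fr .
\end{equation}
Write $\mathbf A=D[1/t]$ with $D$ of sufficiently negative weights. The kernel of \eqref{tangent} is $H^1_g(D)$. By the Bloch--Kato formula \cite[\S2]{Nak}, it has dimension $h^0(D)+\dim D_{\rm cris}(D^\vee(1))^{\varphi=1}$. The cokernel therefore has the dimension of $\Hom_{\rm WD}(\mathrm{WD}(\mathbf A),|\cdot|)$.

The $|\cdot|$-isotypic part of $\mathrm{WD}(\mathbf A)$ has as a basis the maps $N_{ij}$, one for each linked pair. We have
\[\Big[N,\sum_i a_i\,\mathrm{id}_{r_i}\Big]=\sum(a_j-a_i)N_{ij}.\]
The linked pairs form disjoint paths, so the differences $a_j-a_i$ can be chosen freely. The isotypic part thus lies in the image of the monodromy, and the $\Hom$ space vanishes. So \eqref{tangent} is onto.
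\end{proof}

\begin{rmk}
The finer map in \cite[\S3.3]{He}, which also records the unramified parts of the $\eta_i$, is not formally smooth when $N\ne0$. The introduction of \cite{He} says the same of the map to $X$. The computation above shows that the unramified deformations supply exactly the missing tangent directions.
\end{rmk}

\section{Local applications}

\subsection{Bezrukavnikov's functor}

Fix $u\in W$. In this subsection all sheaves are completed at $x_u$. The scheme $X$ is a reduced complete intersection. Each $X_w$ is Cohen--Macaulay and flat over the diagonal Cartan subalgebra \cite[\S\S2.2--2.3]{BHS}. Let $\widetilde\Xi$ be the projective cover of the antidominant simple module in $\tO^B$, and let $\Xi$ be its reduction. We use the following result of \cite{Bez}, in the form recalled in \cite[\S7.2]{HHS}.

\begin{thm}[Bezrukavnikov]\label{bez}
There is an exact functor $\cB$ from the objects of finite length of $\tO^B$ to coherent sheaves on $X$, linear over $\Lambda^B$ through $\kappa_1$. If $M$ is killed by $\fm_{\Lambda^B}$, then $\cB(M)$ is zero or Cohen--Macaulay of dimension $\dim\Fl$. Moreover $\cB(\Xi)\cong\cO_{\kappa_1^{-1}(0)}$, $\cB(\nabla^B_w)\cong\cO_{\overline X_w}$, and $\cB(L_{w_0})$ is a line bundle on $\{\nu=0\}$.
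\end{thm}

Passing to the limit extends $\cB$ to an exact functor on $\tO^B$. It sends a $\Lambda$-free object of $\tO^P$ to zero or to a Cohen--Macaulay module of dimension $\dim X^P$. In particular $\cB(\widetilde\Xi)$ and $\cB(\tN_w^B)$ are cyclic and maximal Cohen--Macaulay, so they are structure sheaves of unions of components. The cycles $[\overline X_v]$, $v\ge u$, are linearly independent, whence $\cB(\widetilde\Xi)\cong\cO_X$ and $\cB(\tN^B_w)\cong\cO_{X_w}$.

The module $\widetilde\Xi$ is self-dual, has each $\tD^B_v$ once in a Verma flag, and surjects onto $\tN^B_w$. So it contains $\tD^B_w$ with $\Lambda^B$-free quotient. Thus $\cB(\tD^B_w)$ is the annihilator in $\cO_X$ of the ideal of $X_w$, that is, $\cB(\tD^B_w)\cong\omega_{X_w}$.

\begin{lem}\label{model}
For $w\in W^P$, the module $\cB(\tD_w)$ is the quotient of $\omega_{X_w}|_{X_w^P}$ by its torsion. It has rank one on $X_w^P$, and $\cB(\tN_w)\cong\cB(\tD_w)^\dagger$.
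\end{lem}

\begin{proof}
Let $X_{v,\fz}$ be the part of $X_v$ over $\fz$. It is Cohen--Macaulay and flat over $\fz$. By Weyl's formula for the Levi subgroup, both $\cB(\tD_w)$ and $\cB(\tN_w)$ have the cycle $\sum_{v\in W_P}\mathrm{sgn}(v)[X_{vw,\fz}]$.

We compute this over the open set $\fz^\circ\subset\fz$ where no root of $\fn_P$ vanishes. There $\nu$ is uniquely conjugate, under the unipotent radical $\mathbf N_P$, to a block diagonal matrix. A flag stable under such a matrix is the sum of its intersections with the blocks. So over $\fz^\circ$ we have
\[X_{vw,\fz}\cong\mathbf N_P\times\fz^\circ\times\overline X{}'_{vw_0'},\]
where the primes refer to the Levi subgroup. By Theorem \ref{bez} for that group, the alternating sum of the $[\overline X{}'_{vw'_0}]$ is the zero section. The zero section occurs only in the term $v=1$. Hence our cycle is $[X_w^P]$, and $X_w^P$ is a component of $X_{w,\fz}$ of multiplicity one.

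Now $\tD_w$ is a quotient of $\tD^B_w\otimes\Lambda$, and $\tN_w$ is a submodule of $\tN_w^B\otimes\Lambda$ with $\Lambda$-free quotient. So $\cB(\tD_w)$ is the image of $\omega_{X_{w,\fz}}$ in its stalk at the generic point of $X_w^P$. Likewise $\cB(\tN_w)$ is the ideal of all sections of $\cO_{X_{w,\fz}}$ supported on $X_w^P$. Since $\End(\omega_{X_{w,\fz}})=\cO_{X_{w,\fz}}$, this ideal is $\Hom(\cB(\tD_w),\omega_{X_{w,\fz}})$.
\end{proof}

\begin{pro}\label{explicit}
We have $\cB(L_w)\cong\mathcal J_w$. For $u\le w$, the number $a(w,u)$ is at least the Cohen--Macaulay type of $Y_w$ at $u$. It equals $1$ if $Y_w$ is smooth at $u$.
\end{pro}

\begin{proof}
The module $\widetilde\Xi$ has quotients $\widetilde\Xi_{\le w}$ and $\widetilde\Xi_{<w}$, filtered by the $\tD_v^B$ with $v\le w$ and $v<w$ respectively. As above, $\cB$ sends them to the structure sheaves of the corresponding reduced unions of components. The surjection $\widetilde\Xi\to\tN_w^B$ factors through $\widetilde\Xi_{\le w}$. Its restriction to $\tD_w^B=\ker(\widetilde\Xi_{\le w}\to\widetilde\Xi_{<w})$ is bijective on the highest weight spaces, so it is the canonical map up to a unit. Applying $\cB$ identifies $\cB(L_w)$ with $\mathcal J_w$.

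The zero section embeds $Y_w$ in $\overline X_w$ and splits the projection to $Y_w$. Hence $\mathcal J_w$ maps onto the ideal of $\bigcup_{v<w}Y_v$ in $\cO_{Y_w}$. This ideal is locally isomorphic to $\omega_{Y_w}$ \cite[\S3.4]{BK}, which gives the bound.

If $Y_w$ is smooth at $u$, the cycle of $\cB(L_w)$ at $x_u$ is the conormal bundle of $Y_w$ with multiplicity one \cite[Theorem 2.4.7]{BHS}. A maximal Cohen--Macaulay module on a smooth scheme is free.
\end{proof}

\begin{rmk}\label{example}
Let $P$ have two blocks of size $r$, and let $b\le r$. Let $Y_w$ be the set of flags whose $b$-dimensional step at $\tau$ meets the first block. Near a flag for which this step is contained in the block, $Y_w$ is smooth over the variety of $r\times b$ matrices of rank less than $b$. By the Eagon--Northcott complex its type is $\binom{r-1}{b-1}$.
\end{rmk}

\subsection{A uniqueness theorem}

Let $u\in W^P$ and $R=\widehat\cO_{X^P,x_u}[[t_1,\dots,t_s]]$. Let $R_w$ be the quotient corresponding to $X_w^P$. It is a domain for $w\ge u$, and zero otherwise. We still write $\cB$ for the functor on $\tO^P$ obtained by adjoining the variables $t_i$.

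\begin{dfn}
An exact $\Lambda$-linear functor $\cM$ from $\tO^P$ to finite $R$-modules is \emph{admissible} if:
\begin{enumerate}
\item[(A1)] for $\Lambda$-free $M$, the module $\cM(M)$ is zero or Cohen--Macaulay of dimension $\dim R$;
\item[(A2)] $\cM(\tD_w)$ is an $R_w$-module;
\item[(A3)] $\cM(L_{w_0})$ is a module over the regular ring $R/(\nu)$.
\end{enumerate}
\end{dfn}

Direct summands of admissible functors are admissible. The module $\cM(\tN_w)$ is $\Lambda$-torsion free and contains $\cM(\tD_w)$ with torsion quotient, so it is also an $R_w$-module.

\begin{pro}\label{rank}
Let $\cM$ be admissible. Then $\cM(L_{w_0})$ is free over $R/(\nu)$, say of rank $m$, and $\cM(\tD_w)$ has rank $m$ over $R_w$ for every $w\ge u$. If $m=0$, then $\cM=0$.
\end{pro}

We call $m$ the \emph{rank} of $\cM$.

\begin{proof}
The object $L_{w_0}$ has a resolution of length $\dim\Lambda$ by $\Lambda$-free objects. So $\cM(L_{w_0})$ has depth at least $\dim R/(\nu)$, and is free.

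Let $m_w$ be the rank of $\cM(\tD_w)$. Let $\fq$ be a minimal prime of $\fm_\Lambda R$. The $z_{\tau,i}$ are a system of parameters of $R_\fq$. By (A1), the length of $\cM(\Delta_w)_\fq$ is the multiplicity of $\cM(\tD_w)_\fq$ for this system. That is $m_w$ times the multiplicity of $R_{w,\fq}$. The same holds for $\cB$, with rank one. So $[\cM(\Delta_w)]=m_w[\cB(\Delta_w)]$ as cycles. Also $[\cM(L_{w_0})]=m[\cB(L_{w_0})]$. By \eqref{weyl},
\[\sum_{w\ge u}\mathrm{sgn}(ww_0)\,(m_w-m)\,[\cB(\Delta_w)]=0 .\]
These cycles are linearly independent. Indeed, the closure of $V_w\cap\kappa_1^{-1}(0)$ contains $x_u$; it occurs in $[\cB(\Delta_w)]$, and it occurs in $[\cB(\Delta_v)]$ only if $v\ge w$. Hence $m_w=m$. If $m=0$, then $\cM$ kills a projective generator.
\end{proof}

\begin{thm}\label{unique}
Let $\cM$ be admissible of rank one, and suppose that $\cM(\tN_w)\cong\cM(\tD_w)^\dagger$. Then $\cM(M)\cong\cB(M)$ for $M=\tD_w$, $\tN_w$ and $L_w$.
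\end{thm}

\begin{proof}
We may assume $w\ge u$. By Lemma \ref{R1}, a maximal Cohen--Macaulay $R_w$-module is a reflexive module over the normalization $R_w'$, since it is the intersection of its localizations in height one. So $\cM(\tD_w)$ and $\cM(\tN_w)$ have classes $c_\Delta,c_\nabla\in\Cl(R'_w)$. Define $c'_\Delta,c'_\nabla$ in the same way from $\cB$. By the assumption and Lemma \ref{model},
\begin{equation}\label{sum}
c_\nabla+c_\Delta=[\omega_{R_w'}]=c'_\nabla+c'_\Delta .
\end{equation}

Put $T=\tN_w/\tD_w$. We claim that for every prime $\fq$ of height one of $R_w$,
\begin{equation}\label{length}
\operatorname{length}\cM(T)_\fq=\operatorname{length}\cB(T)_\fq .
\end{equation}
The prime $\fs=\fq\cap\Lambda$ has height at most one, because $\cB(\tD_w)$ is flat over $\Lambda$. If $\fs=0$, both sides vanish. Otherwise both sides are additive functions of $T$ on the localization at $\fs$ of the category of $\Lambda$-torsion objects. On $\tD_v/\fs$ both equal the length of $R_{v,\fq}/\fs$, because $\cM(\tD_v)$ and $\cB(\tD_v)$ are torsion free of rank one over $R_v$. These classes generate the Grothendieck group (\S\ref{s:O}), so the claim holds.

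By \eqref{length} we have $c_\nabla-c_\Delta=c'_\nabla-c'_\Delta$. With \eqref{sum} this gives $2c_\nabla=2c'_\nabla$, and so $c_\nabla=c'_\nabla$ by Proposition \ref{class}. Choose an isomorphism $\cM(\tN_w)\cong\cB(\tN_w)$. A reflexive submodule of a reflexive module of rank one is determined by its colengths in height one. So by \eqref{length} the isomorphism carries $\cM(\tD_w)$ onto $\cB(\tD_w)$. Finally, $\cM(L_w)$ is the image of $\cM(\tD_w)$ in $\cM(\tN_w)/\fm_\Lambda$, and likewise for $\cB$.
\end{proof}

\section{Global applications}

\subsection{Jacquet modules and duality}

Let $A_0$ be a complete local $\cO_E$-algebra. Let $\mathsf M$ be an $A_0[G]$-module that is finite projective over $A_0[[K]]$.

\begin{dfn}\label{duality}
A \emph{duality} on $\mathsf M$ is a family of coinvariants $t_H\in(\mathsf M\ho_{A_0}\mathsf M^\theta)_H$, indexed by the open pro-$p$ subgroups $H\subset K$, such that:
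\begin{enumerate}
\item[(i)] $t_{H'}$ maps to $[H:H']\,t_H$ for $H'\subset H$;
\item[(ii)] $gt_H=t_{gHg^{-1}}$ for all $g\in G$ with $gHg^{-1}\subset K$;
\item[(iii)] writing $t_H=\sum a_{ij}x_i\otimes y_j$ in $A_0[[H]]$-bases of $\mathsf M$ and $\mathsf M^\theta$, the matrix $(a_{ij})$ is invertible over $A_0[[H]][1/p]$.
\end{enumerate}
An endomorphism $x$ of $\mathsf M$ is \emph{self-adjoint} if $(x\otimes1)t_H=(1\otimes x)t_H$ for all $H$.
\end{dfn}

In this subsection $A_0=\cO_E$ and $\Pi=\Hom^{\rm cont}(\mathsf M,E)$. Let $\sigma_j$ be the twist of $\sigma$ by the universal unramified deformation of the trivial character of $L_P$, taken modulo the $j$-th power of the maximal ideal. For $M\in\tO^P$ of finite length put
\[F_\Pi(M)=\varinjlim_j\Hom_{L_P}(\sigma_j\delta_P^{1/2},J_\Pi(M)).\]
By Bernstein's description of a cuspidal block, this construction is exact on admissible representations. If $L_0\subset L_P$ is compact open, the $L_0$-invariants of the part of $J_\Pi(M)$ with constituents $\sigma\delta_P^{1/2}$ are $F_\Pi(M)\otimes\sigma^{L_0}$.

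\begin{pro}\label{jacquet}
The space $F_\Pi(M)$ is finite dimensional, and is exact in $M$ and in $\mathsf M$. If $\mathsf M$ has a duality and $A$ is a commutative ring of self-adjoint endomorphisms, then $F_\Pi(M^\vee)\cong\Hom_E(F_\Pi(M),E)$ as $A$-modules.
\end{pro}

\begin{proof}
\emph{Step 1: Banach spaces.} Write $M=\bigoplus M_d$, where $\zeta$ acts on $M_d$ by $p^{-d}$. The $M_d$ are finite dimensional and vanish for $d\ll0$. Take $a$ large, and put
\[H=1+p^aM_n(\cO_L),\qquad\fg^\circ=p^{a-2}M_n(\cO_L),\qquad L_0=L_P\cap H,\qquad N_0=N_P\cap H.\]
By a \emph{lattice} we mean a $\fg^\circ$-stable sum $M^\circ$ of $\cO_E$-lattices in the $M_d$. Call it \emph{finite} if it is finitely generated under $\fg^\circ\cap\overline\fn_P$. Finite lattices exist for large $a$.

A lattice defines norms on $M$ and on $M^*=\bigoplus M_d^*$. The group $H$ acts on the completions by the exponential series. Put $\cS(M^\circ)=(\Pi\ho\widehat{M^*})^H$. Its elements are the $H$-equivariant maps $\phi:\widehat M\to\Pi$ whose components $\phi_d:M_d\to\Pi$ tend to zero. So $\cS(M^\circ)\subset\mathsf V(M)^{P\cap H}$. A basis of $\mathsf M$ over $\cO_E[[H]]$ identifies $\cS(M^\circ)$ with a finite power of $\widehat{M^*}$. The operator $U$ acts on $\cS(M^\circ)$ as a multiple of $[H\zeta H]$. It is compact, because $\zeta$ acts on $M_d^*$ by $p^d$.

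\emph{Step 2: if $M^\circ$ is finite and $\phi\in\mathsf V(M)^{P\cap H}$, then $U^j\phi\in\cS(M^\circ)$ for large $j$.} The images of the generators of $M^\circ$ are analytic vectors, so $\|\phi_d\|=O(C^d)$ for some $C$. We have $\|(\zeta\phi)_d\|=p^{-d}\|\phi_d\|$. The component of an element of $N_0$ that lowers degrees by $e$ has norm at most $p^{-e/n}$, since $|p^{2i}/i!|\le p^{-i}$. Thus $U\phi$ satisfies the same estimate with $C$ replaced by $\max(C/p,p^{-1/n})$.

After iterating we may assume that $\phi_d\to0$. Then $\phi$ is continuous and $\fg$-equivariant, so it is fixed by an open subgroup of $H$. By the Iwahori decomposition, $\zeta^j\phi$ is fixed by $H\cap\zeta^jH\zeta^{-j}$ for large $j$. Hence $U^j\phi$ is fixed by $H$.

\emph{Step 3: exactness.} Write $\{c\}$ for the generalized eigenspace of $U$. We have
\begin{equation}\label{incl}
\cS(M^\circ)\{c\}\subset J_\Pi(M)^{L_0},
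\end{equation}
with equality for finite $M^\circ$ by Step 2. So $J_\Pi(M)$ is admissible. A finite lattice induces finite lattices on submodules and quotients, by noetherianity. The resulting sequences of spaces $\cS$ are exact, and so are those coming from exact sequences of modules $\mathsf M$. Generalized eigenspaces of compact operators preserve exactness.

\emph{Step 4: duality.} The formula $t(f)=\mathrm{vol}(H')\,t_{H'}(f)$, for $f$ fixed by $H'$, defines a $G$-invariant linear form on the smooth vectors of $\Pi\ho\Pi^\theta$. Let $M^\circ$ be finite, and let $M^{\circ\vee}\subset M^\vee$ be the dual lattice, which need not be finite. Then $\cS(M^{\circ\vee})=(\Pi^\theta\ho\widehat M)^H$. Contracting and applying $t$ gives a pairing
\[\cS(M^\circ)\times\cS(M^{\circ\vee})\longrightarrow E .\]
By (iii), in suitable bases it is a sum of copies of the pairing of $\widehat{M^*}$ with $\widehat M$. So it is non-degenerate.

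Let $g\in L_P$. For large $j$, the elements $g'=g\zeta^j$ and ${}^tg'$ are positive for the Iwahori decomposition of $H$, and act continuously on the coefficient spaces. Invariance of $t$ shows that $[Hg'H]$ is adjoint to $[H\,{}^tg'H]$. In particular $U$ is self-adjoint, so the pairing is perfect on the $\{c\}$-parts. By \eqref{incl} we get $\dim J_\Pi(M)^{L_0}\le\dim J_\Pi(M^\vee)^{L_0}$. Exchanging $M$ and $M^\vee$ gives equality. So $J_\Pi(M)^{L_0}$ and $J_\Pi(M^\vee)^{L_0}$ are in perfect duality.

On these spaces $[Hg'H]$ acts as $\delta_P(g')^{-1}[L_0g'L_0]$. Hence $[L_0gL_0]$ is adjoint to $[L_0{}^tgL_0]$ for all $g\in L_P$. By Gelfand--Kazhdan \cite{GK}, the $\theta$-twist of $\sigma\delta_P^{1/2}$ is its contragredient. So the parts with constituents $\sigma\delta_P^{1/2}$ are dual to each other, compatibly with $A$. The Krull--Schmidt theorem removes the factor $\sigma^{L_0}$.
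\end{proof}

\subsection{Patching}\label{s:patch}

Assume Hypothesis \ref{TW}. Choose a finite set $\Sigma$ of split places containing those above $p$, those where $U_v$ is not hyperspecial, and some place not above $p$. For $v\in\Sigma\setminus\{\wp\}$, replace $U_v$ by a sufficiently small principal congruence subgroup. Let $\mathcal H$ be the tensor product of the Hecke algebras over $E$ at these places. The original space of forms, with types imposed if desired, is the image of an idempotent $e\in\mathcal H$. Until \S\ref{s:end} we work at the smaller level.

\begin{pro}\label{patch}
There are a local homomorphism $S_\infty=\cO_E[[s_1,\dots,s_h]]\to R_\infty=R^\wp\ho R^\square_{\overline\rho_L}$ and an $R_\infty[G]$-module $M_\infty$, with dual Banach representation $\Pi_\infty$, with the following properties.
\begin{enumerate}
\item $M_\infty$ is finite projective over $S_\infty[[K]]$. Also $\Pi_\infty[s_1,\dots,s_h]=\widehat S(U^\wp,\mathcal V)_{\overline\rho}$, on which $R_\infty$ acts through a surjection onto the Hecke algebra.
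\item $R^\wp$ is a power series ring over the completed tensor product of the local lifting rings at $\Sigma\setminus\{\wp\}$, taken potentially semistable above $p$. The ring $R^\wp[1/p]$ has pure dimension $h-n^2-\dim\Fl$.
\item For $H$ compact open, $R^\square_{\overline\rho_L}$ acts on $\Hom_H(L(\lambda),\Pi_\infty)$ through a potentially semistable lifting ring.
\item The action of $\mathcal H$ lifts to $M_\infty[1/p]$ and commutes with $R_\infty[G]$.
\item $M_\infty$ has a duality over $S_\infty$ for which $R_\infty$ is self-adjoint.
\end{enumerate}
\end{pro}

\begin{proof}
Properties (1)--(3) come from the construction of \cite[\S2 and Lemma 4.17]{CEG}; see \cite[\S3.2]{BHS1} for general tame level. The module $M_\infty$ is a limit of modules $M_Q$, after framing variables are adjoined. Here $Q$ runs over a sequence of sets of Taylor--Wiles places, and $M_Q$ is a direct summand of completed homology of level $U_1(Q)$. It is projective over $\cO_E[\Delta_Q][[K]]$, where $\Delta_Q$ is the group of diamond operators. We take the limit along an ultrafilter, as in \cite[\S9]{Sch}. The Hecke operators in $\mathcal H$ act on all the $M_Q$, each after multiplication by a fixed power of $p$. This gives (4).

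For (5), choose an orthogonal basis of the hermitian space. Conjugating matrix entries is an $F^+$-automorphism $\iota$ of $\mathbb G$. At a split place it differs from $\theta$ by an inner automorphism. At an inert place it carries $U_v$ to a conjugate subgroup, because $\mathbb G(F_v^+)$ acts transitively on the lattices whose dual is a given scalar multiple of themselves.

At $v\in Q$, the group $U_0(v)$ is a parahoric subgroup with two blocks. Its subgroup $U_1(v)$ is cut out by the determinant of the second block \cite[\S5]{Th}. Both are stable under $\operatorname{Ad}(d_v)\theta$, where $d_v$ is the identity on the first block and a uniformizer on the second.

We can therefore choose an adelic element $\gamma$ such that $\theta'=\operatorname{Ad}(\gamma^{-1})\iota$ preserves the level, equals $\operatorname{Ad}(d_v)\theta$ at $v\in Q$, and equals $\theta$ at the other split places. The map $\vartheta(x)=\iota(x)\gamma$ is a homeomorphism of $\mathbb G(F^+)\backslash\mathbb G(\mathbb A^\infty_{F^+})$, and $\vartheta(xg)=\vartheta(x)\theta'(g)$.

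Let $\sum_iv_i\otimes v_i'$ be a non-zero invariant tensor in $\mathcal V\otimes\mathcal V^\theta$, scaled to be integral. Put
\[t_{Q,H}=\sum_x\sum_i\,[x,v_i]\otimes[\vartheta(x),v_i'],\]
where $x$ runs over the finite set of double cosets of level $U_0(Q)H$, and $[x,v]$ denotes the corresponding class in completed homology. Since $\theta'$ inverts $\Delta_Q$, this is a well-defined element of the $H$-coinvariants of the tensor product over $\cO_E[\Delta_Q]$. It satisfies (i) and (ii). The level acts freely and $\vartheta$ permutes the double cosets. So (iii) holds, and the inverse matrix has denominators bounded independently of $Q$.

At each split place, $g\mapsto\theta'(g)^{-1}$ fixes the diagonal matrices. The Hecke operators of diagonal matrices are therefore self-adjoint. These operators topologically generate the unramified Hecke algebra, through which the deformation ring acts. They also include the operators at $Q$ used in \cite[Proposition 5.9]{Th} to cut out $M_Q$. So the projector onto $M_Q$ is self-adjoint, and $M_Q$ inherits a duality.

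Let $t_H$ be the ultralimit of the $t_{Q,H}$ in the finite quotients of $(M_\infty\ho_{S_\infty}M_\infty^\theta)_H$. Conditions (i) and (ii) and self-adjointness are identities, so they pass to the limit. Condition (iii) passes to the limit by the bound on the denominators.
\end{proof}

Let $y$ be the point of $R_\infty[1/p]$ defined by $\rho$. Its completed local ring is $\widehat R^\wp\ho R_{\rho_L}$.

We recall what we need about patched Bernstein eigenvarieties from \cite[\S\S3.3, 4.2 and Appendix A.1]{BD}. The version with one place $\wp$ is recalled in \cite[\S5.1]{He2}. Let $(P',\sigma',\mu)$ satisfy \eqref{point}, and let $\bD_i'$ correspond to the factors of $\sigma'$. Near this point the eigenvariety is a reduced rigid space $\mathcal E$. \'Etale locally, it is the support of the coherent sheaf whose fibre at $(y',\eta)$ is dual to
\[\Hom_{L_{P'}}\big(\sigma'\delta_{P'}^{1/2}\otimes V_{P'}(\mu)\otimes\boxtimes_i(\eta_i\circ\det),\,J_{P'}(\Pi_\infty[\fm_{y'}]^{\an})\big).\]
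Here the $\eta_i$ are characters of $L^\times$ close to $1$. The following facts hold.
\begin{itemize}
\item[(E1)] The Sen polynomial at $\tau$ has the roots $\mu_{\tau,j}-j+1+\mathrm{wt}_\tau(\eta_i)$, for $j$ in the $i$-th block.
\item[(E2)] After a proper birational base change $\mathcal E'\to\mathcal E$, the module $D_{\rm rig}[1/t]$ has a filtration whose graded pieces are locally the $\bD'_i(\eta_i)$.
\end{itemize}

Under Hypothesis \ref{loc}, specializing (E1) and (E2) at $y$ gives the following.

\begin{lem}\label{necessary}
If $(P',\sigma',\mu)$ satisfies \eqref{point}, then $(P',\sigma')$ comes from a refinement, and $\mu=\lambda_w$ for some $w\in W^{P'}$.\qed
\end{lem}

\subsection{The patching functor}

Fix a refinement $\cF$ and put $u=w_\cF$. Let $\Pi_j=\Pi_\infty[s_1^j,\dots,s_h^j]$, and let $I_j\subset\Lambda$ be generated by the $z_{\tau,i}^j$. For $M\in\tO^P$ define
\[\cM(M)=\varprojlim_j\Hom_E\big(F_{\Pi_j}(M/I_jM)[\fm_y^\infty],E\big).\]
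This functor is exact, by Proposition \ref{jacquet} and the Artin--Rees lemma. If $M$ is $\Lambda$-free, then exactness in both variables and a count of lengths show that $\cM(M)$ is finite free over $\Lambda_\infty=\Lambda[[s_1,\dots,s_h]]$.

Choose a power series ring $R_0\subset\widehat R^\wp$ over which $\widehat R^\wp$ is finite. By Proposition \ref{smooth}, the ring $R=R_0\ho R_\cF^\square$ has the form considered in \S4.3.

\begin{pro}\label{admissible}
The action of $R_{\rho_L}$ on $\cM$ factors through $R_\cF$, and the functor $\cM^\square=\cM\ho_{R_\cF}R_\cF^\square$ is admissible over $R$. Moreover $\cM^\square(\tN_w)\cong\cM^\square(\tD_w)^\dagger$. If $\fm_\Lambda M=0$, then
\begin{equation}\label{fibre}
\Hom_E(\cM(M)/\fm_y,E)=\Hom_G(\mathbf I(M),\Pi(\rho)).
\end{equation}
\end{pro}

\begin{proof}
The ring $\Lambda$ and the unramified deformations together form the deformation ring $R_\eta$ of the trivial character of $(L^\times)^k$. It acts on $\cM$. By the universal property of $\tD_w$, the module $\cM(\tD_w)$ is the completed stalk at $(y,1)$ of the sheaf defining $\mathcal E$ for $(P,\sigma,\lambda_w)$.

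Since $\mathcal E$ is reduced, its completed local ring embeds in the product of those of $\mathcal E'$ at the points above $(y,1)$. At each such point the filtration of (E2) specializes to the one given by $\cF$, since the $r_i$ are distinct. So $R_{\rho_L}\ho R_\eta$ acts on $\cM(\tD_w)$ through $R_\cF$. The value of $\cM$ on a projective object embeds in a sum of modules $\cM(\tD_w)\otimes\operatorname{Frac}\Lambda$. Hence the same holds for every $\cM(M)$.

As $R_{\rho_L}\to R_\cF$ is onto, the maximal ideal of $R_\eta$ kills $\cM(M)/\fm_y$. Now \eqref{fibre} follows from \eqref{adj}.

By Propositions \ref{smooth} and \ref{patch}(2), we have $\dim\Lambda_\infty=\dim\widehat R^\wp\ho R_\cF$. This gives (A1). It follows that $\cM^\square(\tD_w)$ is supported on a union of components $\Spec R_v$. Its annihilator is radical, because $\mathcal E$ is reduced. By (E1) we have $\kappa_2=w^{-1}\kappa_1$ on its support, and this identity fails on $\Spec R_v$ for $v\ne w$. This gives (A2). Property (A3) follows from Proposition \ref{patch}(3) and the equality in \eqref{incl}.

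It remains to prove the duality. The ring $S_\infty/(s_1^j,\dots,s_h^j)$ is a Frobenius algebra over $\cO_E$. Multiplying $t_H$ by $\prod_i\sum_{a+b=j-1}s_i^a\otimes s_i^b$ gives a duality over $\cO_E$ on the module dual to $\Pi_j$, with $R_\infty$ self-adjoint. Also $(\tD_w/I_j)^\vee\cong\tN_w/I_j$. By Proposition \ref{jacquet}, the modules $\cM(\tN_w)$ and $\Hom_{\Lambda_\infty}(\cM(\tD_w),\Lambda_\infty)$ over $\widehat R^\wp\ho R_\cF$ become isomorphic modulo $(I_j,s_1^j,\dots,s_h^j)$, for every $j$. Finite modules over a complete local ring that are isomorphic modulo every power of the maximal ideal are isomorphic \cite{Gur}.
\end{proof}

\subsection{Classicality}

\begin{proof}[Proof of Theorem \ref{A}]
By Lemma \ref{necessary} and \eqref{fibre}, the functor $e\cM^\square$ is non-zero for some refinement. It is admissible, so $e\cM^\square(L_{w_0})\ne0$ by Proposition \ref{rank}. By \eqref{fibre} there is a non-zero map $\mathbf I(L_{w_0})\to e\Pi(\rho)$.

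For any refinement and any $w$, no constituent of $\ker(\mathbf I(L_w)\to C(w))$ embeds in $\Pi(\rho)$, by \eqref{other}, \eqref{adj} and Lemma \ref{necessary}. So every map from this kernel to $\Pi(\rho)$ is zero, and
\begin{equation}\label{cosocle}
\Hom_G(\mathbf I(L_w),\Pi(\rho))=\Hom_G(C(w),\Pi(\rho)).
\end{equation}
The case $w=w_0$ proves the theorem.
\end{proof}

\subsection{Companion points and the locally analytic socle}\label{s:end}

\begin{proof}[Proof of Theorems \ref{B} and \ref{C}]
By Theorem \ref{A}, $\rho$ is attached to an automorphic representation $\pi$ of $\mathbb G$. Its base change is cuspidal, since $\rho$ is irreducible. So $\pi_v$ is generic for $v\in\Sigma$. By local--global compatibility and \cite[\S1.2]{All}, the ring $\widehat R^\wp$ is regular, and we take $R_0=\widehat R^\wp$. By \cite[Th\'eor\`emes 5.4 and 5.9]{Lab}, $\pi$ is unique and has multiplicity one. Therefore
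\[\Hom_G(C(w_0),\Pi(\rho))=\bigotimes_{v\in\Sigma\setminus\{\wp\}}\pi_v^{U_v}\]
is an absolutely simple $\mathcal H$-module. Let $m'$ be its dimension.

Let $\cF$ be any refinement. By \eqref{fibre} and \eqref{cosocle}, the functor $\cM^\square$ has rank $m'$. Its ring of natural endomorphisms is finite over $R$, since $\tO^P$ has a projective generator. Because of the action of $\mathcal H$, this ring surjects onto
\[\End_E(\cM^\square(L_{w_0})\otimes_RE)\cong M_{m'}(E).\]
As $R$ is complete, matrix units lift. We obtain $\cM^\square\cong\cM_1^{\oplus m'}\oplus\cM_0$, where $\cM_1$ has rank one and $\cM_0$ has rank zero. By Proposition \ref{rank}, $\cM_0=0$ and $\cM_1$ is indecomposable.

The Krull--Schmidt theorem now gives $e\cM^\square\cong\cM_1^{\oplus m}$. With Proposition \ref{admissible} it also gives $\cM_1(\tN_w)\cong\cM_1(\tD_w)^\dagger$. Theorem \ref{unique} applies to $\cM_1$, so
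\[e\cM^\square(\Delta_w)\cong\cB(\Delta_w)^{\oplus m},\qquad e\cM^\square(L_w)\cong\cB(L_w)^{\oplus m}.\]
By Lemma \ref{model} and Proposition \ref{explicit}, the fibres at the closed point have dimensions $m\,b_P(w,w_\cF)$ and $m\,a(w,w_\cF)$. The two formulas follow from \eqref{fibre}, \eqref{adj} and \eqref{cosocle}.

The last assertion of Theorem \ref{B} now follows from Lemma \ref{necessary}. Finally, an irreducible Orlik--Strauch representation is a quotient of $\cF^G_{\overline{P'}}(L(\mu)^*,\sigma'\delta_{P'}^{-1/2})$ for some cuspidal $\sigma'$. If it embeds in $\Pi(\rho)$, then $(P',\sigma',\mu)$ satisfies \eqref{point}. It is then the irreducible quotient of some $\mathbf I(L_w)$, which is $C(w)$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{All} P. Allen, \emph{Deformations of polarized automorphic Galois representations and adjoint Selmer groups}, Duke Math. J. 165 (2016).
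\bibitem{Bez} R. Bezrukavnikov, \emph{On two geometric realizations of an affine Hecke algebra}, Publ. Math. IH\'ES 123 (2016).
\bibitem{BW} A. Bj\"orner, M. Wachs, \emph{Bruhat order of Coxeter groups and shellability}, Adv. Math. 43 (1982).
\bibitem{Br} C. Breuil, \emph{Vers le socle localement analytique pour $\GL_n$ II}, Math. Ann. 361 (2015).
\bibitem{BD} C. Breuil, Y. Ding, \emph{Bernstein eigenvarieties}, arXiv:2109.06696.
\bibitem{BD2} C. Breuil, Y. Ding, \emph{Hodge filtration and crystalline representations of $\GL_n$}, arXiv:2512.12153.
\bibitem{BHS1} C. Breuil, E. Hellmann, B. Schraen, \emph{Une interpr\'etation modulaire de la vari\'et\'e trianguline}, Math. Ann. 367 (2017).
\bibitem{BHS} C. Breuil, E. Hellmann, B. Schraen, \emph{A local model for the trianguline variety and applications}, Publ. Math. IH\'ES 130 (2019).
\bibitem{BK} M. Brion, S. Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Birkh\"auser, 2005.
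\bibitem{CEG} A. Caraiani, M. Emerton, T. Gee, D. Geraghty, V. Pa\v sk\=unas, S. W. Shin, \emph{Patching and the $p$-adic local Langlands correspondence}, Camb. J. Math. 4 (2016).
\bibitem{Cor} A. Cortez, \emph{Singularit\'es g\'en\'eriques et quasi-r\'esolutions des vari\'et\'es de Schubert pour le groupe lin\'eaire}, Adv. Math. 178 (2003).
\bibitem{Em} M. Emerton, \emph{Jacquet modules of locally analytic representations of $p$-adic reductive groups I}, Ann. Sci. \'ENS 39 (2006).
\bibitem{Fos} R. Fossum, \emph{The divisor class group of a Krull domain}, Springer, 1973.
\bibitem{GK} I. Gelfand, D. Kazhdan, \emph{Representations of the group $\GL(n,K)$ where $K$ is a local field}, in Lie groups and their representations, Halsted, 1975.
\bibitem{Gur} R. Guralnick, \emph{Lifting homomorphisms of modules}, Illinois J. Math. 29 (1985).
\bibitem{He} Y. He, \emph{Companion points and locally analytic socle conjecture for Steinberg case}, arXiv:2401.13242.
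\bibitem{He2} Y. He, \emph{Toward the $p$-adic Hodge parameters in the potentially crystalline representations of $\GL_n$}, arXiv:2602.21063.
\bibitem{HHS} E. Hellmann, V. Hernandez, B. Schraen, \emph{Patching and multiplicities of $p$-adic eigenforms}, arXiv:2406.01129.
\bibitem{Lab} J.-P. Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, in On the stabilization of the trace formula, Int. Press, 2011.
\bibitem{Man} J. Manning, \emph{Patching and multiplicity $2^k$ for Shimura curves}, Algebra Number Theory 15 (2021).
\bibitem{Nak} K. Nakamura, \emph{Classification of two-dimensional split trianguline representations of $p$-adic fields}, Compos. Math. 145 (2009).
\bibitem{OS} S. Orlik, M. Strauch, \emph{On Jordan--H\"older series of some locally analytic representations}, J. Amer. Math. Soc. 28 (2015).
\bibitem{Qian} L. Qian, \emph{The local companion points conjecture}, arXiv:2510.00281.
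\bibitem{Sch} P. Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. \'ENS 51 (2018).
\bibitem{Soe} W. Soergel, \emph{Kategorie $\cO$, perverse Garben und Moduln \"uber den Koinvarianten zur Weylgruppe}, J. Amer. Math. Soc. 3 (1990).
\bibitem{Th} J. Thorne, \emph{On the automorphy of $l$-adic Galois representations with small residual image}, J. Inst. Math. Jussieu 11 (2012).
\bibitem{Wu} Z. Wu, \emph{Local models for the trianguline variety and partially classical families}, arXiv:2103.03823.
\bibitem{Zel} A. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups II}, Ann. Sci. \'ENS 13 (1980).
\end{thebibliography}

\end{document}
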